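# On Arhangelskii's problem for Lindelöf spaces with points $G_\delta$

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Call $X$ an *A-space* if it is a Lindelöf Hausdorff space in which every singleton is a $G_\delta$. Arhangelskii [Ar] proved that a first countable A-space has at most $\mathfrak c=2^{\aleph_0}$ points, and asked whether first countability is needed. Shelah [Sh, 3.1] forced a counterexample together with GCH.

In section 2 we prove that the bound is consistent: **after the Levy collapse of a measurable cardinal to $\aleph_2$, every A-space has at most $\aleph_1$ points.** So, relative to a measurable, Arhangelskii's question is independent of ZFC and of ZFC + GCH. The bound is also consistent with Martin's Axiom and a large continuum. Its consistency is listed as open in [Ta2, §4].

Further consistent counterexamples were found by Gorelic [Go], Knight [Kn], Dow [Do] and Usuba [Us1]. In the other direction, Shelah [Sh, 4.1] used a weakly compact cardinal to exclude the size $\aleph_2$ in a model of CH $+\ 2^{\aleph_1}>\aleph_2$. Tall [Ta1] used a supercompact to exclude all sizes in $[\aleph_2,2^{\aleph_1})$. He also obtained the bound $\aleph_1$ for spaces which stay Lindelöf after countably closed forcing, and Scheepers [Sc] reduced the hypothesis for this to a measurable. None of these results excludes all A-spaces of size $2^{\aleph_1}$, and Dow's example shows that countably closed forcing can destroy an A-space.

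Section 1 excludes the size $2^{\aleph_1}$ and contains the main argument. It needs only a weakly compact cardinal, which is optimal for that step. We do not know whether section 2 needs a measurable.

Section 3 shows that the general inequality $|X|\le 2^{L(X)\psi(X)}$, for Lindelöf degree $L$ and pseudocharacter $\psi$, is refutable in ZFC.

**Notation.** $p\le q$ means that $p$ is stronger. An order is $\mu$-closed if decreasing sequences of length $<\mu$ have lower bounds. Throughout, $\mu$ is regular and uncountable. For a set $a$ of ordinals, $\mathbb C(a)$ is the product of the trees ${}^{<\mu}\gamma$ $(0\ne\gamma\in a)$, with supports of size $<\mu$. For inaccessible $\kappa>\mu$, the Levy collapse $\mathbb C(\kappa)$ is $\mu$-closed and $\kappa$-c.c. It forces $\kappa=\mu^+=2^\mu$ and $\mu^{<\mu}=\mu$, hence $\mathfrak c\le\mu$.

## §1. On A-spaces with $2^\mu$ points

**1.1 Theorem.** *Let $\kappa>\mu$ be weakly compact and let $G\subseteq\mathbb C(\kappa)$ be generic over $V$. In $V[G]$ there is no A-space of cardinality $\kappa=2^\mu$.*

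PROOF: Work in $V[G]$ and let $X$ be an A-space. Its cardinality plays no role until after Fact B.

For $x\in X$ the set $X\setminus\{x\}$ is an $F_\sigma$, hence Lindelöf. So it is covered by countably many open sets, each disjoint from a neighbourhood of $x$. This gives open neighbourhoods $U_0(x)\supseteq U_1(x)\supseteq\cdots$ of $x$ with
$$\bigcap_{n<\omega}\overline{U_n(x)}=\{x\}.\tag{1}$$
Fix a base $\mathcal B$ containing every $U_n(x)$, and call its members basic.

Let $Q$ be a nonempty $\mu$-closed partial order, with a relation $q\triangleleft W$ between $Q$ and $\mathcal B$. Say that $W$ *meets* $q$ if $p\triangleleft W$ for some $p\le q$. We call $Q$ a *virtual point* of $X$ if:

* (a) $p\le q$, $q\triangleleft W$ and $W\subseteq W'$ imply $p\triangleleft W'$; and $q\triangleleft W$, $q\triangleleft W'$ imply $W\cap W'\ne\emptyset$;
* (b) if the basic sets $W_k$ $(k<\omega)$ cover $X$, then each $q\in Q$ is met by some $W_k$;
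* (c) for all $x\in X$ and $q\in Q$ there are $p\le q$ and $n$ such that $U_n(x)$ does not meet $p$.

A point is *near* $q$ if each of its basic neighbourhoods meets $q$. For $p\in P\subseteq Q$, a basic set is *$P$-large at $p$* if it meets every $p'\le p$ which lies in $P$.

A *link* on $Q$ is a sequence $E$ of binary relations $E_0\supseteq E_1\supseteq\cdots$ on $Q$, each preserved when either argument is strengthened. It *splits* if for all $q$ and $n$ there are $q_0,q_1\le q$ with $q_0E_nq_1$. It is a *test* if:

* (d) whenever $q\in Q$ and $Z\subseteq\{(n,p):qE_np\}$ has size at most $\mu$, there are at least two points $x\in X$ such that $U_n(x)$ meets $p$ for all $(n,p)\in Z$.

A *scheme* is a family $\langle q_\sigma:\sigma\in{}^{\le\omega}2\rangle$ in $Q$ such that $q_\tau\le q_\sigma$ when $\sigma\subseteq\tau$. A test $E$ *guards side* $i<2$ of the scheme if
$$q_{\sigma^\frown i}\ E_{|\sigma|}\ q_{\sigma^\frown(1-i)}\qquad\text{for all }\sigma\in{}^{<\omega}2 .$$

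[*Explanation:* Read $q\triangleleft W$ as "$q$ forces a new point into $W$". Points chosen along the branches of a scheme must accumulate at some branch, from the left or from the right. On a guarded side, a test traps the accumulation point in all the closures in (1) for two different points, which is absurd. Weak compactness gives a test for one side. Accumulation then has to occur on the other side, and we use those accumulation points to build a test for that side too.]

**Fact A.** *Let $Q$ be a virtual point.*

1. *If $y$ is near $q$ and $q\triangleleft W$, then $y\in\overline W$.*
2. *If $p\in P\subseteq Q$, there is a point $y_P(p)$ each of whose basic neighbourhoods is $P$-large at some $p'\le p$ in $P$. In particular $y_P(p)$ is near $p$.*

PROOF OF A: The first part follows from (a). If the second fails, there is a cover by basic sets $W_k$ $(k<\omega)$, none of which is $P$-large at any $p'\le p$ in $P$. Choose $p=p_0\ge p_1\ge\cdots$ in $P$ so that $W_k$ does not meet $p_{k+1}$. A lower bound of this sequence in $Q$ contradicts (b). $\square_A$

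List ${}^\omega2$ without repetition as $\langle s_\xi:\xi<\mathfrak c\rangle$. For $s\ne t$ let $\Delta(s,t)$ be the first place where they differ, and put
$$\Sigma^i_n(t)=\{s\ne t:\ \Delta(s,t)\ge n\text{ and }t(\Delta(s,t))=i\}.$$

**Fact B.** *Let $\langle q_\sigma\rangle$ be a scheme in a virtual point, and suppose each side in $J\subseteq\{0,1\}$ is guarded by some test. Then there are $p_\xi\le q_{s_\xi}$ $(\xi<\mathfrak c)$ with the following property. For any points $y_\xi$ near $p_\xi$, there are $y\in X$, $t\in{}^\omega2$ and $i\in\{0,1\}\setminus J$ such that*
$$y\in\overline{\{y_\xi:s_\xi\in\Sigma^i_n(t)\}}\quad\text{for all }n .$$
*In particular, no scheme has both sides guarded.*

PROOF OF B: By induction on $\eta<\mathfrak c$ we define $p^\eta_\xi$ for $\eta\le\xi<\mathfrak c$, decreasing in $\eta$. Start with $p^0_\xi=q_{s_\xi}$. At limits take lower bounds, which exist as $\eta<\mathfrak c\le\mu$.

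At step $\eta$ let $t=s_\eta$. Suppose $i\in J$ is guarded by $E$. If $\xi>\eta$, $s_\xi\in\Sigma^i_0(t)$ and $m=\Delta(s_\xi,t)$, then $q_t\le q_{(t\restriction m)^\frown i}$ and $p^\eta_\xi\le q_{(t\restriction m)^\frown(1-i)}$. Hence $q_tE_mp^\eta_\xi$.

By (d) there is one point $x^i_\eta$ such that $U_{\Delta(s_\xi,t)}(x^i_\eta)$ meets $p^\eta_\xi$ for all these $\xi$. Strengthen each of these conditions to witness this. Apply (d) to the strengthened conditions, to get such a point $\tilde x^i_\eta\ne x^i_\eta$, and strengthen once more. The two sides concern disjoint sets of $\xi$'s. So we obtain $p^{\eta+1}_\xi\le p^\eta_\xi$ with
$$p^{\eta+1}_\xi\triangleleft U_n(x^i_\eta)\quad\text{and}\quad p^{\eta+1}_\xi\triangleleft U_n(\tilde x^i_\eta)\tag{2}$$
whenever $\xi>\eta$, $i\in J$ and $s_\xi\in\Sigma^i_n(s_\eta)$. Put $p_\xi=p^\xi_\xi$.

Let $y_\xi$ be near $p_\xi$. Since $\operatorname{cf}\mathfrak c>\omega$ and $X$ is Lindelöf, there is
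$$y\in\bigcap_{\eta<\mathfrak c}\overline{\{y_\xi:\xi>\eta\}}.$$
Take an ultrafilter on $\mathfrak c$ which contains all final segments and along which $y_\xi$ converges to $y$. Along it, $s_\xi$ converges in the Cantor space to some $t=s_\eta$. For one $i<2$ the ultrafilter contains $\{\xi:s_\xi\in\Sigma^i_0(t)\}$, and therefore contains $\{\xi>\eta:s_\xi\in\Sigma^i_n(t)\}$ for every $n$. Thus
$$y\in\overline{\{y_\xi:\xi>\eta,\ s_\xi\in\Sigma^i_n(t)\}}\quad\text{for all }n.$$
Suppose $i\in J$. By (2) and Fact A(1), $y$ lies in $\overline{U_n(x^i_\eta)}\cap\overline{U_n(\tilde x^i_\eta)}$ for all $n$. By (1), $x^i_\eta=y=\tilde x^i_\eta$, a contradiction. So $i\notin J$.

The last assertion follows because near points exist, by Fact A(2). $\square_B$

From now on assume, towards a contradiction, that the set of points of $X$ is $\kappa$. Pass to the coarser topology generated by the sets $U_n(x)$ and $X\setminus\overline{U_n(x)}$. It is Lindelöf and Hausdorff, and (1) still holds. So we may assume $|\mathcal B|=\kappa$.

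Write $\mathcal H$ for $H(\kappa)^{V[G]}$. By the $\kappa$-c.c., each member of $\mathcal H$ is the value of a $\mathbb C(\gamma)$-name in $V_\kappa$, for some $\gamma<\kappa$.

**Fact C.** *Let $A\subseteq\mathcal H$. In $V$ there are transitive models $N,M$ of ZFC without power set, of size $\kappa$ and closed under sequences of length $<\kappa$, and an elementary $j:N\to M$ with critical point $\kappa$, such that:*

1. *$V_\kappa\in N$, $\mathcal H\in N[G]$ and $A\in N[G]\cap M[G]$;*
2. *$R=\mathbb C([\kappa,j(\kappa)))$ is $\mu$-closed and of size $\kappa$ in $V[G]$;*
3. *if $G'\subseteq R$ is generic over $V[G]$, then $j$ extends to an elementary $j:N[G]\to M[G][G']$ which fixes every member of $\mathcal H$.*

PROOF OF C: Take a name $\dot A\subseteq V_\kappa$ for $A$. Take a transitive $N\prec H(\kappa^+)^V$ of size $\kappa$, closed under sequences of length $<\kappa$, with $\dot A,V_\kappa\in N$. The embedding characterization of weak compactness [Cu, §16] provides $M$ and $j$ as stated. We have $\dot A=j(\dot A)\cap V_\kappa\in M$.

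By the closure of $M$, $j(\mathbb C(\kappa))=\mathbb C(j(\kappa))\cong\mathbb C(\kappa)\times R$. As $j$ fixes $V_\kappa$ pointwise, it lifts and fixes $\mathcal H$ pointwise. The order $R$ stays $\mu$-closed because $G$ adds no sequences of ordinals of length $<\mu$. $\square_C$

**Fact D.** *$X$ has a virtual point of cardinality $\kappa$.*

PROOF OF D: Apply Fact C to a set coding an enumeration of $\mathcal B$ and the sets $U_n(x)$. For $r\in R$ let $r\triangleleft W$ mean $r\Vdash\kappa\in j(W)$. Clause (a) is clear. A countable cover by basic sets belongs to $N[G]$, and its image covers $j(X)=j(\kappa)$, which contains $\kappa$. This gives (b). Finally $\bigcap_n j(U_n(x))=\{x\}$ does not contain $\kappa$, which gives (c). $\square_D$

We take the underlying set of a virtual point $Q$ of size $\kappa$ to be $\kappa$, and write $Q_\beta$ for its suborder on $\beta<\kappa$. A *path* in $Q_\beta$ is a decreasing sequence $\langle g_\xi:\xi<\mu\rangle$ in $Q_\beta$, not necessarily strictly decreasing.

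Call a link $E$ on $Q$ *reversible* if there are a club $C\subseteq\kappa$ and, for $\beta\in C$, families $\mathcal D_\beta$ of at most $\mu$ open dense subsets of $Q_\beta$, with the following property. For every $\beta\in C$ and every path $\langle g_\xi\rangle$ in $Q_\beta$ entering each member of $\mathcal D_\beta$, there is $z\in X$ such that:

* (e) for all $\xi<\mu$ and $n<\omega$ there are $p\le g_\xi$ in $Q_\beta$ and $\zeta<\mu$ such that $pE_ng_\zeta$ and $U_n(z)$ is $Q_\beta$-large at $p$.

The *full link* is the one with $E_n=Q\times Q$ for all $n$.

**Claim E.** *On a virtual point of size $\kappa$, the full link is reversible, and so is every test which splits.*

PROOF OF E: Write $y_\beta(p)$ for $y_{Q_\beta}(p)$. For $q,r\in Q_\beta$ put
$$F_\beta(q,r)=\bigcap_{n<\omega}\overline{\{y_\beta(p):p\in Q_\beta,\ p\le q,\ pE_nr\}}.$$
This set shrinks when $q$ is strengthened and grows when $r$ is strengthened. We first find a club $C$ such that
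$$\text{for all }\beta\in C\text{ and }q\in Q_\beta\text{ there is }r\le q\text{ in }Q_\beta\text{ with }F_\beta(q,r)\ne\emptyset.\tag{3}$$
For the full link take $C=\kappa$ and $r=q$.

Let $E$ be a test which splits. Below each $q\in Q$ build a scheme whose side $0$ is guarded by $E$, and fix conditions $p_\xi$ for it by Fact B with $J=\{0\}$. This attaches at most $\mathfrak c<\kappa$ conditions to $q$. Let $C$ consist of the $\beta$ such that $Q_\beta$ contains all conditions attached to its members.

Given $\beta\in C$ and $q\in Q_\beta$, apply Fact B to the scheme of $q$ and the points $y_\xi=y_\beta(p_\xi)$. We get $y$ and $t$, necessarily with $i=1$. Put $r=q_t$. If $s_\xi\in\Sigma^1_n(t)$ and $\sigma=t\restriction\Delta(s_\xi,t)$, then $p_\xi\le q_{\sigma^\frown0}$, $r\le q_{\sigma^\frown1}$ and $|\sigma|\ge n$. Hence $p_\xi E_nr$. So $y\in F_\beta(q,r)$, proving (3).

For $\beta\in C$ and $q\in Q_\beta$, let $D_q$ consist of those $r\in Q_\beta$ which either have no common extension with $q$ in $Q_\beta$ or satisfy $F_\beta(q,r)\ne\emptyset$. It is open, and (3) applied to extensions of $q$ shows that it is dense. Let $\mathcal D_\beta=\{D_q:q\in Q_\beta\}$.

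Suppose a path $\langle g_\xi\rangle$ enters all these sets. Then the closed sets
$$K_\xi=\overline{\bigcup_{\zeta<\mu}F_\beta(g_\xi,g_\zeta)}\qquad(\xi<\mu)$$
are nonempty and decreasing. Since $X$ is Lindelöf, they have a common point $z$.

Given $\xi$ and $n$, the open set $U_n(z)$ intersects some $F_\beta(g_\xi,g_\zeta)$. It therefore contains a point $y_\beta(p)$ with $p\le g_\xi$ and $pE_ng_\zeta$. So it is $Q_\beta$-large at some $p'\le p$ in $Q_\beta$, and $p'$ witnesses (e). $\square_E$

**Claim F.** *Let $E$ be a reversible link on a virtual point $Q$ of size $\kappa$. There are a virtual point $R$ of size $\kappa$ and links $\hat E,E'$ on $R$ such that:*

1. *$E'$ is a test, and $\hat E$ is a test if $E$ is;*
2. *for all $r\in R$ and $n$ there are $r_0,r_1\le r$ with $r_0\hat E_nr_1$ and $r_1E'_nr_0$.*

PROOF OF F: Let $C$ and $\langle\mathcal D_\beta\rangle$ witness reversibility, and let
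$$T=\{(n,x,q):U_n(x)\text{ meets }q\}.$$
Apply Fact C to a set coding these objects, $E$ and the order of $Q$. The assertion that they witness reversibility quantifies only over $\mathcal H$, so it holds in $N[G]$.

In $M[G][G']$ we have $\kappa\in j(C)$. Restricting $j(Q)$, $j(E)$ and $j(T)$ to ordinals below $\kappa$ gives back $Q$, $E$ and $T$. The entry $\mathcal D^*$ of $j(\langle\mathcal D_\beta\rangle)$ at $\kappa$ is thus a family of open dense subsets of $Q$.

Every $\mathcal D_\beta$ is the value of a $\mathbb C(\gamma)$-name in $V_\kappa$ for some $\gamma<\kappa$. By elementarity, there are $r^*\in R$ and $\gamma\in[\kappa,j(\kappa))$ such that
$$r^*\Vdash\mathcal D^*\in V[G][G'\restriction\gamma].$$
Replace $R$ by its part below $r^*$.

*The virtual point and $\hat E$.* Define $\pi_0:{}^{<\mu}\gamma\to Q$ by induction on length. Let $\pi_0(\emptyset)=0$. Let $\pi_0(s^\frown\alpha)=\alpha$ if $\alpha$ is a condition of $Q$ extending $\pi_0(s)$, and $\pi_0(s^\frown\alpha)=\pi_0(s)$ otherwise. At limit lengths take the least ordinal which is a lower bound in $Q$ of the earlier values. Then $\pi_0\in M[G]$.

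For $r\in R$ put $\pi(r)=\pi_0(r(\gamma))$. The map $\pi$ preserves order, and
$$\text{if }p\le\pi(r),\text{ then }p=\pi(r')\text{ for some }r'\le r.\tag{4}$$
Define $r\triangleleft W$ to mean $\pi(r)\triangleleft W$, and $r\hat E_nr'$ to mean $\pi(r)E_n\pi(r')$. By (4), a basic set meets $r$ exactly when it meets $\pi(r)$. Hence $R$ is a virtual point, and $\hat E$ is a link which is a test if $E$ is.

*The link $E'$.* Let $h:\mu\to\gamma$ be the function added by coordinate $\gamma$ of $G'$, and let $g_\xi=\pi_0(h\restriction\xi)$. This is a path in $Q$, and it belongs to $M[G][G']$. As $h$ is generic over $V[G][G'\restriction\gamma]$, the path enters every open dense subset of $Q$ in that model. In particular it enters every member of $\mathcal D^*$.

By elementarity there is $z<j(\kappa)$ such that:

* (f) for all $\xi<\mu$ and $n<\omega$ there are $p\le g_\xi$ in $Q$ and $\zeta<\mu$ such that $pE_ng_\zeta$, and $(n,z,p')\in j(T)$ for all $p'\le p$ in $Q$.

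We have $z\ge\kappa$. Otherwise $z\in X$, and by (c) and genericity some $U_n(z)$ does not meet some $g_\xi$. Then $(n,z,p)\notin T$ for all $p\le g_\xi$, contrary to (f).

In $V[G]$, fix an $R$-name $\dot z$ for such a $z$, and define
$$rE'_nr'\iff r\Vdash\text{“}(n,\dot z,p)\in j(T)\text{ for every }p\in Q\text{ with }p\le\pi(r')\text{”}.$$
This is a link, since $(n+1,x,q)\in T$ implies $(n,x,q)\in T$.

To check (d), let $Z\subseteq\{(n,r'):rE'_nr'\}$ have size at most $\mu$, and let $x_0\in X$. The set $Z'=\{(n,\pi(r')):(n,r')\in Z\}$ belongs to $\mathcal H$, so $j$ fixes both $Z'$ and $x_0$. If $r\in G'$, then $z$ witnesses in $M[G][G']$ that
$$\exists x<j(\kappa)\ \big[x\ne x_0\text{ and }(n,x,p)\in j(T)\text{ for all }(n,p)\in Z'\big].$$
By elementarity some $x\in X\setminus\{x_0\}$ has $U_n(x)$ meeting $r'$ for all $(n,r')\in Z$. As $x_0$ was arbitrary, there are at least two such points. So $E'$ is a test.

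*Part 2.* Given $r$ and $n$, take $G'$ containing $r$. Then $\pi(r)=g_\xi$, where $\xi$ is the length of $r(\gamma)$. Take $p\le\pi(r)$ and $\zeta$ from (f). Choose $r_1\le r$ in $G'$ which forces "$(n,\dot z,p')\in j(T)$ for all $p'\le p$ in $Q$", and such that $r_1(\gamma)$ has length at least $\zeta$. Then $\pi(r_1)\le g_\zeta$, so $pE_n\pi(r_1)$. By (4) choose $r_0\le r$ with $\pi(r_0)=p$. Now $r_0\hat E_nr_1$ and $r_1E'_nr_0$. $\square_F$

*End of the proof of 1.1.* Start with the virtual point of Fact D. By Claim E its full link is reversible. So Claim F yields a virtual point of size $\kappa$ with a test $E$ which splits.

By Claim E again, $E$ is reversible. A second use of Claim F yields a virtual point with two tests $\hat E,E'$ satisfying part 2 of that claim. Use part 2 at each finite node, and $\mu$-closure at the branches, to build a scheme with
$$q_{\sigma^\frown0}\ \hat E_{|\sigma|}\ q_{\sigma^\frown1}\qquad\text{and}\qquad q_{\sigma^\frown1}\ E'_{|\sigma|}\ q_{\sigma^\frown0}.$$
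Both its sides are guarded, contradicting Fact B. $\square_{1.1}$

## §2. Concerning A-spaces of any size

**2.1 Theorem.** *Let $\kappa>\mu$ be measurable and let $G\subseteq\mathbb C(\kappa)$ be generic over $V$. In $V[G]$ every A-space has cardinality at most $\mu$.*

The reduction to 1.1 uses the generic embedding behind the ideal of [GJM]. It also uses a tree of covers of the kind found in [Sh, §4], [Ta1] and [Sc].

PROOF: Suppose $X\supseteq\kappa$ is an A-space in $V[G]$. We find a closed subspace of cardinality exactly $\kappa$. Since a measurable cardinal is weakly compact, this contradicts 1.1.

Fix $U_n(x)$ as in (1), and let $\mathcal B$ consist of all open sets. Let $j:V\to M$ be the ultrapower by a normal measure on $\kappa$. The order $R=\mathbb C([\kappa,j(\kappa)))$ is $\mu$-closed in $V[G]$, and forcing with it extends $j$ to $V[G]$. Put $r\triangleleft W$ iff $r\Vdash\kappa\in j(W)$. Since $\kappa$ belongs to $j(X)$ and is not in the range of $j$, the proof of Fact D shows that $R$ is a virtual point.

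By (c) and the Lindelöf property, for each $q\in R$ there are conditions $q^k\le q$ and an open cover $\{O^k:k<\omega\}$ of $X$ such that $O^k$ does not meet $q^k$. Iterate this, taking lower bounds at limits. We get conditions $q_s$ $(s\in{}^{<\mu}\omega)$, decreasing along branches, and open covers $\{O_{s^\frown k}:k<\omega\}$ such that $O_{s^\frown k}$ does not meet $q_{s^\frown k}$.

By Fact A(2) choose $d_s$ near $q_s$. Then
$$d_t\notin O_{s^\frown k}\quad\text{whenever }s^\frown k\subseteq t.\tag{5}$$
The set $D=\{d_s:s\in{}^{<\mu}\omega\}$ has size at most $\mu$.

For $x\in\overline D$ we have $\bigcap_n\overline{U_n(x)\cap D}=\{x\}$. So $x$ is determined by $\langle U_n(x)\cap D:n<\omega\rangle$, and $|\overline D|\le2^\mu=\kappa$.

Conversely, let $x_\xi\in X$ for $\xi<\mu$. Choose $b\in{}^\mu\omega$ inductively so that $x_\xi\in O_{b\restriction(\xi+1)}$. By the Lindelöf property there is
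$$x\in\bigcap_{\eta<\mu}\overline{\{d_{b\restriction\zeta}:\eta<\zeta<\mu\}}\subseteq\overline D.$$
By (5), $x$ lies in no $O_{b\restriction(\xi+1)}$, so it differs from every $x_\xi$. Thus $|\overline D|>\mu$, and $|\overline D|=\kappa$. $\square_{2.1}$

**2.2 Conclusion.** *If a measurable cardinal is consistent, then the statement "every A-space has at most $\mathfrak c$ points" is independent of ZFC + GCH. It can also be forced together with MA $+\ \mathfrak c=\mu$, starting from GCH and a measurable above the regular uncountable cardinal $\mu$.*

PROOF: Start with GCH and a measurable $\kappa$. Taking $\mu=\aleph_1$ in 2.1 gives the statement together with GCH. Its negation is consistent with GCH by [Sh, 3.1].

For the second assertion, first force MA $+\ \mathfrak c=\mu$ by a c.c.c. order of size $\mu$. This keeps $\kappa$ measurable. Then apply 2.1. The collapse adds no sequences of ordinals of length $<\mu$. So it preserves $\mathfrak c=\mu$, and it preserves MA, which need only be checked for orders of size $<\mathfrak c$. $\square_{2.2}$

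**2.3 Remarks.**

1. The spaces are not assumed regular. Hausdorffness cannot be weakened to $T_1$, because Juhász constructed $T_1$ examples of arbitrarily large size below the first measurable (see [Ta1]).
2. By 2.2, CH does not yield an A-space with $2^{\aleph_1}$ points, nor one with more than $\aleph_2$ points. This concerns the question asked after [Sh, 4.1]. Conclusion 2.2 also answers [Ta2, Problem 4.10], on Menger spaces.
3. Usuba [Us1], [Us2] showed that if CH holds and $\aleph_2$ is not weakly compact in $L$, then there is a regular A-space with more than $\aleph_1$ points. His space consists of nodes and bounded branches of an $\omega_2$-Aronszajn tree, some replaced by copies of the reals. So it has at most $2^{\aleph_1}$ points. Together with 1.1, this shows that "GCH + there is no A-space of size $\aleph_2$" is equiconsistent with a weakly compact cardinal.

**2.4 Question.** The consistency strength of "CH + every A-space has at most $\aleph_1$ points" lies between a weakly compact and a measurable. What is it exactly?

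## §3. More on the bound, for uncountable parameters

Here $L(X)$ is the least infinite $\nu$ such that every open cover has a subcover of size at most $\nu$. Also $\psi(X)$ is the least infinite $\nu$ such that every singleton is an intersection of at most $\nu$ open sets. One might hope to extend 2.2 to the inequality $|X|\le2^{L(X)\psi(X)}$ for all Hausdorff spaces. This is impossible.

**3.1 Theorem (ZFC).** *There is a zero-dimensional Hausdorff space $X$ with $L(X)\le\mathfrak c$, $\psi(X)\le\mathfrak c$ and $|X|=2^{2^{\mathfrak c}}$.*

The idea of replacing nodes of a tree by copies of another space comes from [Do] and [Us1]. We use Bernstein subsets of $\beta\omega$ as the fibres.

PROOF: Let $\lambda=2^{\mathfrak c}$. The space $\beta\omega$ has weight $\mathfrak c$, so it has at most $\lambda$ closed sets. Each infinite closed set has $\lambda$ points [En, 3.6.14]. A diagonalization of length $\lambda$ gives pairwise disjoint sets $B_\alpha\subseteq\beta\omega$ $(\alpha\le\lambda)$, each intersecting every infinite closed set. Choose $\rho_\alpha\in B_\alpha$.

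For $t\in{}^{\le\lambda}2$ write $|t|$ for its length, and write $t\wedge b$ for the longest common initial segment of $t$ and $b$. Put
$$X_t=\{t\}\times B_{|t|},\qquad X=\bigcup_tX_t,\qquad[u]=\bigcup_{t\supseteq u}X_t,\qquad[b]^+=[b]\setminus X_b.$$
Then $|X|=2^\lambda$. For $b\in{}^{\le\lambda}2$ define $f_b:X\to\beta\omega$ by
$$f_b(t,\rho)=\begin{cases}\rho&\text{if }t\subseteq b,\\ \rho_{|t\wedge b|}&\text{otherwise.}\end{cases}$$
Give $X$ the weakest topology in which each $f_b$ is continuous and each $[u]$, for $u$ of successor length, is clopen. It is zero-dimensional and Hausdorff, and each $[b]^+$ is clopen.

For $\alpha<|b|$ let $S(b,\alpha)=[(b\restriction\alpha)^\frown(1-b(\alpha))]$. The space is partitioned into $X_b$, $[b]^+$ and the sets $X_{b\restriction\alpha}\cup S(b,\alpha)$ for $\alpha<|b|$. The map $f_b$ sends $X_{b\restriction\alpha}\cup S(b,\alpha)$ into $B_\alpha$, and is constantly $\rho_\alpha$ on $S(b,\alpha)$. Hence for $\rho\in B_{|b|}$,
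$$\{(b,\rho)\}=f_b^{-1}\{\rho\}\setminus[b]^+ .$$
This gives $\psi(X)\le\mathfrak c$.

A local base at $(b,\rho)$ is formed by the sets
$$O(b,\xi,W)=\big([b\restriction\xi]\setminus[b]^+\big)\cap f_b^{-1}(W),$$
where $\xi\le|b|$ is zero or a successor and $W\ni\rho$ is clopen. Indeed, if $b\subseteq c$ then $f_c=f_b$ outside $[b]^+$. If $b\not\subseteq c$ then $f_c$ is constant on $[b\restriction(|b\wedge c|+1)]$. Also, each generating cone or complement of a cone which contains $(b,\rho)$ includes a set $[b\restriction\xi]\setminus[b]^+$. In particular each $X_b$ is homeomorphic to $B_{|b|}$.

Fix an open cover of $X$, and call a set *small* if at most $\mathfrak c$ members of the cover suffice to cover it. Each $X_b$ is small, having weight at most $\mathfrak c$.

**Fact G.** *For every $b$, all but finitely many $S(b,\alpha)$ are small.*

PROOF OF G: Suppose $\alpha_0<\alpha_1<\cdots$ are exceptions, with supremum $\delta$. The closure of $\{\rho_{\alpha_n}:n<\omega\}$ contains a point $\rho\in B_\delta$, and $\rho$ differs from every $\rho_{\alpha_n}$. So every neighbourhood of $\rho$ contains infinitely many of the $\rho_{\alpha_n}$. Therefore every neighbourhood of $(b\restriction\delta,\rho)$ includes some $S(b,\alpha_n)$. But this point has a small neighbourhood. $\square_G$

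**Fact H.** *Let $Y_b$ be the union of the $X_t$ for $t\subseteq b$ and of those $S(b,\alpha)$ which are small. Then $Y_b$ is small.*

PROOF OF H: Use induction on $|b|$. The step is immediate unless $|b|$ is a limit of cofinality greater than $\mathfrak c$. In that case cover $X_b$ by at most $\mathfrak c$ small sets $O(b,\xi,W)$. The complement in $\beta\omega$ of the union of these $W$ is closed and misses $B_{|b|}$, so it is finite.

Choose $\zeta<|b|$ above all the $\xi$ used, such that this finite set misses $B_\alpha$ for $\zeta\le\alpha<|b|$. The chosen sets cover $X_{b\restriction\alpha}\cup S(b,\alpha)$ for all these $\alpha$. The remaining part of $Y_b$ lies in $Y_{b\restriction\zeta}$, which is small. $\square_H$

*End of the proof of 3.1.* If $[t]$ is not small, then $t$ has two incomparable extensions whose cones are not small. Otherwise the $u\supseteq t$ with $[u]$ not small form a chain, with union $b$. Then $[b]^+$ is small and $[t]\subseteq Y_b\cup[b]^+$, contradicting Fact H.

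So if $X=[\emptyset]$ is not small, we can choose $t_0=\emptyset$ and incomparable $t_{n+1},t'_{n+1}\supseteq t_n$ whose cones are not small. For $b=\bigcup_nt_n$, infinitely many $S(b,\alpha)$ are not small, contrary to Fact G. Thus $L(X)\le\mathfrak c$. $\square_{3.1}$
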